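\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\D}{\mathbf D}
\newcommand{\M}{\mathcal M}
\newcommand{\R}{\mathcal R}
\newcommand{\F}{\mathcal F}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Four}{Four}

\begin{document}

\title[Classification of wild character varieties]
{Painlev\'e monodromy manifolds, Fourier transform and the classification of wild character varieties}
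\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we classify the wild character varieties of complex dimension two for the groups $GL_n(\C)$, with no restriction on the rank, the genus, the order of the poles or their ramification. We show that, up to finitely many points, each of them is a Painlev\'e monodromy manifold, an affine del Pezzo surface of type $E_6$, $E_7$ or $E_8$, or the torus $(\C^*)^2$. This proves for $GL_n(\C)$ the Betti form of a classification conjectured by Boalch. We also show that in every dimension $d\geq4$ there are only finitely many families of wild character varieties, and that all of them occur in rank at most $3d$. Along the way we prove that the Fourier transform is an algebraic isomorphism of wild character varieties.
\end{abstract}

\maketitle

\section{Introduction}

Each Painlev\'e equation expresses the constancy of the monodromy and Stokes data of a linear system of rank two on the Riemann sphere, and these data fill out an affine cubic surface, the \emph{monodromy manifold} of the equation. Van der Put and Saito \cite{vdPS} found that exactly ten families of rank two systems have a surface as their space of monodromy data. Chekhov, Mazzocco and Rubtsov \cite{CMR} gave this list a geometric meaning: the ten families correspond to spheres with holes and bordered cusps, all obtained from the sphere with four holes by colliding holes and removing cusps.

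The restriction to rank two is not intrinsic to the problem. Meromorphic connections of any rank, on any compact Riemann surface, have spaces of monodromy and Stokes data, known as \emph{wild character varieties} \cite{B1,BY1}; see \cite{FMN} for a comparison with the decorated character varieties of \cite{CMR}. Infinitely many types of connection, of unbounded rank and with arbitrarily complicated poles, give varieties of dimension two. It is therefore natural to ask whether there are monodromy surfaces beyond the known ones. Besides the Painlev\'e cubics and the torus, three families are known. They come from Fuchsian systems with three poles, and Etingof, Oblomkov and Rains \cite{EOR} identified them with del Pezzo surfaces of degree $3$, $2$, $1$ with a nodal anticanonical curve removed. We call them the \emph{affine del Pezzo surfaces} of type $E_6$, $E_7$, $E_8$. Boalch \cite{B3} proposed the resulting list as a conjectural classification of the non-abelian Hodge spaces of complex dimension two.

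We prove that the list is complete for the general linear groups. For us a wild character variety parametrises the irreducible connections with prescribed formal type at each pole. For generic semisimple formal monodromies all connections are irreducible and this is the usual affine quotient, but we need no genericity assumption.

\begin{theorem}\label{th:surfaces}
Let $\M$ be a wild character variety of dimension two for $GL_n(\C)$, of any rank and genus, with arbitrary and possibly ramified irregular singularities. Then $\M$ is isomorphic, as an algebraic variety, to the complement of a finite set in one of the following surfaces:
\begin{itemize}
\item[(a)] a Painlev\'e monodromy manifold;
\item[(b)] an affine del Pezzo surface of type $E_6$, $E_7$ or $E_8$;
\item[(c)] the torus $(\C^*)^2$.
\end{itemize}
If $\M$ is affine, the finite set is empty.
\end{theorem}

A finite list exists in every dimension. By a \emph{family} we mean the varieties obtained by fixing the shape of the monodromy relation and letting the eigenvalues of the formal monodromies vary (see Section \ref{se:wild}).

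\begin{theorem}\label{th:finite}
Let $d\geq4$. Every wild character variety of dimension $d$ for a general linear group is isomorphic to one of rank at most $3d$. Up to isomorphism, the wild character varieties of dimension $d$ belong to finitely many families.
\end{theorem}

Our method is to simplify a connection on $\PP^1$ by three operations:
\begin{itemize}
\item \emph{M\"obius transformation} of the independent variable;
\item \emph{twist}, that is, tensor product with a connection of rank one;
\item \emph{Fourier transform}.
\end{itemize}
In dimension two the process ends at one of the thirteen types in Table \ref{tab:list}. The ten Painlev\'e types are those of \cite{vdPS,CMR} with all multiplicities multiplied by an integer $m\geq1$. The types $E_6,E_7,E_8$ have three regular singular points, at each of which the eigenvalues have equal multiplicities. Jordan blocks are allowed, as explained in Section \ref{se:wild}.

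\begin{table}[ht]
\begin{center}
\begin{tabular}{|c||c|c|c|}\hline
Type & Rank & Katz invariants & Cusps on each hole\\ \hline
$PVI$ & $2m$ & $(0,0,0,0)$ & $(0,0,0,0)$\\
$PV$ & $2m$ & $(0,0,1)$ & $(0,0,2)$\\
$PV_{deg}$ & $2m$ & $(0,0,1/2)$ & $(0,0,1)$\\
$PIV$ & $2m$ & $(0,2)$ & $(0,4)$\\
$PIII^{D_6}$ & $2m$ & $(1,1)$ & $(2,2)$\\
$PIII^{D_7}$ & $2m$ & $(1/2,1)$ & $(1,2)$\\
$PIII^{D_8}$ & $2m$ & $(1/2,1/2)$ & $(1,1)$\\
$PII^{FN}$ & $2m$ & $(0,3/2)$ & $(0,3)$\\
$PII^{JM}$ & $2m$ & $3$ & $6$\\
$PI$ & $2m$ & $5/2$ & $5$\\ \hline\hline
Type & Rank & \multicolumn{2}{c|}{Multiplicities at the three poles}\\ \hline
$E_6$ & $3m$ & \multicolumn{2}{c|}{$(m,m,m),\ (m,m,m),\ (m,m,m)$}\\
$E_7$ & $4m$ & \multicolumn{2}{c|}{$(2m,2m),\ (m,m,m,m),\ (m,m,m,m)$}\\
$E_8$ & $6m$ & \multicolumn{2}{c|}{$(3m,3m),\ (2m,2m,2m),\ (m,m,m,m,m,m)$}\\ \hline
\end{tabular}
\vspace{0.2cm}
\end{center}
\caption{The reduced formal data of dimension two on $\PP^1$.}
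\label{tab:list}
\end{table}

\begin{theorem}\label{th:reduction}
Let $L$ be an irreducible connection on a Zariski open subset of $\PP^1$, whose wild character variety has dimension $d>0$. A finite sequence of the three operations, depending only on the formal data of $L$, turns $L$ into a connection of one of the types in Table \ref{tab:list} if $d=2$, and into a connection of rank at most $3d$ if $d>2$. Each operation induces an algebraic isomorphism of wild character varieties.
\end{theorem}

The case $d=0$ is the theory of rigid connections, which can be reduced to rank one by the theorems of Katz \cite{Katz} and Arinkin \cite{Ar}. Our reduction steps are theirs. For Fuchsian systems the reduced types with $d=2$ were found by Kostov \cite{Ko}, and the finiteness statement with the bound $3d$ is due to Oshima \cite{Os}. Hiroe and Oshima \cite{HO} extended the finiteness of reduced types, and their classification for small $d$, to \emph{unramified} irregular singularities. This underlies the study of four-dimensional Painlev\'e equations in \cite{HKNS}. Five of the ten Painlev\'e types are ramified, however. In the ramified case Dou\c cot \cite{D1,D2} has constructed invariants of the Fourier transform and analysed special classes of connections. Our first contribution is an estimate, Lemma \ref{le:local}, which controls arbitrary ramification.

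A different approach is due to Rains \cite{Ra1,Ra2}, who describes moduli spaces of equations by sheaves on anticanonical rational surfaces and recovers Sakai's surfaces in dimension two. His equivalences may turn a differential equation into a difference equation. They also concern the algebraic structure on the space of equations, which the Riemann--Hilbert map does not preserve, so they do not identify the character varieties.

Two further steps are needed to pass from formal data to varieties. The first is that the Fourier transform is algebraic on Stokes data. For several classes of connections this is proved in \cite{B2,DH}, and the transform of general Stokes data is described in \cite{Ma,Mo}. We give a short general proof which uses no explicit formula: the graph of the transform is a cohomology jump locus. The second is that for $m>1$ the Painlev\'e types of Table \ref{tab:list} give no new surfaces. We show this by means of a Frobenius map to rank two, whose components are determinants.

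Our results concern the algebraic varieties for $GL_n(\C)$. We do not treat other structure groups, non-trivial Betti weights or hyperk\"ahler metrics.

The paper is arranged as follows. In Section \ref{se:wild} we recall the wild character varieties and their dimension. In Section \ref{se:fourier} we prove that the Fourier transform is algebraic. In Section \ref{se:reduced} we describe the data whose rank cannot be lowered by our reduction steps, and prove Theorems \ref{th:reduction} and \ref{th:finite}. In Section \ref{se:surfaces} we identify the surfaces case by case and prove Theorem \ref{th:surfaces}.

\section{Wild character varieties and their dimension}\label{se:wild}

\subsection{Formal types}

Let $\Psi$ be a connection of rank $n$ over $\C(\!(z)\!)$. It has $n$ \emph{exponential factors} $q_1,\dots,q_n$. These are polynomials without constant term in a root of $z^{-1}$, and their list is Galois invariant. We write $\deg q\in\mathbb Q_{\geq0}$ for the order of the pole of $q$, with $\deg0=0$, and call $q$ \emph{unramified} if it is a polynomial in $z^{-1}$. The factors of an irreducible formal connection $V$ of rank $r$ form one Galois orbit of length $r$. Every indecomposable formal connection is a Jordan block built on a single irreducible $V$.

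\begin{df}
For $V$ irreducible and $j\geq1$, let $m_{(V,j)}$ be the number of Jordan blocks of $\Psi$ built on $V$ which have length at least $j$. A \emph{part} of $\Psi$ is a pair $\alpha=(V,j)$ whose \emph{multiplicity} $m_\alpha$ is positive. We put $r_\alpha=\rk V$ and denote by $q_\alpha$ one of the factors of $V$. The part is \emph{ramified} if $r_\alpha>1$.
\end{df}

For a regular singularity with semisimple monodromy the parts are just the eigenvalues. In general
$$
n=\sum_\alpha r_\alpha m_\alpha,\qquad \dim\End(\Psi)=\sum_\alpha m_\alpha^2,\qquad \dim\Hom(V,\Psi)=m_{(V,1)},
$$
where $\End$ and $\Hom$ denote horizontal maps. For any Puiseux polynomial $q$ and $t\geq0$ put
$$
N_q(t)=\#\{i:\deg(q_i-q)\leq t\},\qquad
\sigma(q)=\sum_{i=1}^n\deg(q_i-q)=\int_0^\infty\bigl(n-N_q(t)\bigr)\,dt .
$$
The irregularity of $\Psi^\vee\otimes\Psi$ is $\sum_i\sigma(q_i)$. The contribution of $\Psi$ to the dimension is
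\begin{equation}\label{eq:delta}
\delta(\Psi)=n^2+\Irr(\Psi^\vee\otimes\Psi)-\dim\End(\Psi)=n^2+\sum_\alpha m_\alpha c_\alpha,
\end{equation}
where
$$
c_\alpha=r_\alpha\sigma(q_\alpha)-m_\alpha .
$$

\begin{df}
We call $\Psi$ \emph{scalar} if $\Psi\cong V^{\oplus n}$ with $\rk V=1$, and \emph{tame} if all its factors are equal. We call it \emph{binary} if $n=2m$ and $\Psi$ has either exactly two parts, both unramified of multiplicity $m$, or exactly one part, with $r_\alpha=2$ and multiplicity $m$. The \emph{Katz invariant} of a binary type is $\kappa=\max\deg(q_i-q_j)\in\frac12\mathbb Z_{\geq0}$.
\end{df}

For a binary type (\ref{eq:delta}) gives
\begin{equation}\label{eq:binary}
\delta(\Psi)=\frac{n^2}{2}\bigl(1+\lceil\kappa\rceil\bigr).
\end{equation}
In the Painlev\'e rows of Table \ref{tab:list} all singular points are binary, and a point with Katz invariant $\kappa$ corresponds to a hole with $2\kappa$ cusps as in \cite{CMR}. In the last three rows all points are tame, and the table lists the multiplicities of their parts.

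\subsection{The varieties}

\emph{Formal data} $\D$ consist of a compact Riemann surface $\Sigma$ of genus $g$, a finite subset $S$, and an isomorphism class of formal connections $\Psi_x$ of rank $n$ for each $x\in S$. We write $\delta_x$ for $\delta(\Psi_x)$, and similarly for other local invariants. Points with trivial formal type may be added to $S$ or removed from it.

By the irregular Riemann--Hilbert correspondence, algebraic connections on $\Sigma\setminus S$ with formal data $\D$ correspond to solutions of the monodromy relation
\begin{equation}\label{eq:stokes}
\prod_{i=1}^g[X_i,Y_i]\ \prod_{x\in S}C_x^{-1}\,S_{x,1}\cdots S_{x,k_x}\,h_x\,C_x=1,
\end{equation}
up to changes of frame. The Stokes matrices $S_{x,j}$ range over unipotent groups, one for each singular direction, each defined by a pattern of vanishing matrix entries. There are at most $\Irr(\Psi_x^\vee\otimes\Psi_x)$ singular directions at $x$. The formal monodromy $h_x$ is a block permutation matrix in a fixed twisted conjugacy class. The \emph{shape} of (\ref{eq:stokes}) consists of $g$, $n$, the patterns of the Stokes groups, and the block structures and Jordan types of the $h_x$.

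Let $\R(\D)$ be the variety of solutions which correspond to irreducible connections, and $\M(\D)$ its quotient by the changes of frame. We use the following facts \cite{B1,BY1,BY2}. The map $\R(\D)\to\M(\D)$ is a principal bundle. The \emph{wild character variety} $\M(\D)$ is smooth, symplectic and quasi-affine. If it is not empty, which we always assume, it has pure dimension
\begin{equation}\label{eq:dim}
d=2+(2g-2)n^2+\sum_{x\in S}\delta_x .
\end{equation}

\section{Fourier transform of wild character varieties}\label{se:fourier}

In this section $\Sigma=\PP^1$ and $d>0$, so that $n\geq2$. A M\"obius transformation does not change (\ref{eq:stokes}), and a twist multiplies each $h_x$ by a scalar. Both are therefore algebraic isomorphisms.

Assume $\infty\in S$, let $j:U=\PP^1\setminus S\to\mathbb A^1$ be the inclusion, and let $L$ be an irreducible connection on $U$. We recall the standard properties of the Fourier transform \cite{Ma,BE,Ar}.
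\begin{itemize}
\item[(F1)] The transform $\Four(j_{!*}L)$ of the middle extension is the middle extension of an irreducible connection $\hat L$. The operation $L\mapsto\hat L$ is an involution up to $z\mapsto-z$.
\item[(F2)] If $\Psi_x^\nabla$ denotes the horizontal sections, then
$$
\rk\hat L=\sum_{x\neq\infty}\bigl(n+\Irr\Psi_x-\dim\Psi_x^\nabla\bigr)+\sum_{i=1}^n\max(\deg q_{\infty,i}-1,0).
$$
\item[(F3)] (Stationary phase.) The formal type of $\hat L$ at infinity and its vanishing cycles at finite points are obtained from the same objects for $L$ by $\C$-linear functors, the local Fourier transforms.
\end{itemize}
Hence the formal data $\hat\D$ of $\hat L$ depend only on $\D$, and we obtain a bijection $\M(\D)\to\M(\hat\D)$. A connection of rank one on an open subset of $\PP^1$ is determined by its formal data, so $d>0$ forces $\rk\hat L\geq2$.

\begin{theorem}\label{th:fourier}
The bijection $\M(\D)\to\M(\hat\D)$ is an isomorphism of algebraic varieties.
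\end{theorem}

\begin{proof}
Write $\R=\R(\D)$ and $\hat\R=\R(\hat\D)$. Let $\Gamma\subset\M(\D)\times\M(\hat\D)$ be the graph of the bijection and $\tilde\Gamma\subset\R\times\hat\R$ its preimage.

\emph{Step 1: the graph is a jump locus.} Let $\hat U\subset\mathbb A^1$ be the domain of the connections with data $\hat\D$, with coordinate $w$. For a point $(L,L')$ of $\R\times\hat\R$ consider the integrable connection
$$
\mathcal N=(L\boxtimes L'^\vee)\otimes\mathcal E\qquad\hbox{on }U\times\hat U,
$$
where $\mathcal E$ is the rank one connection with horizontal section $e^{zw}$. Integrating first along $U$, we find for the algebraic de Rham cohomology
\begin{equation}\label{eq:jump}
H^0(\mathcal N)=0,\qquad H^1(\mathcal N)=\Hom\bigl(L',\Four(j_*L)|_{\hat U}\bigr).
\end{equation}
The quotient $j_*L/j_{!*}L$ is supported at points. So $\Four(j_*L)|_{\hat U}$ contains $\hat L$, and its other composition factors have rank one. Since $L'$ is irreducible of rank at least two, $H^1(\mathcal N)$ has dimension one on $\tilde\Gamma$ and vanishes elsewhere.

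\emph{Step 2: the cohomology depends algebraically on the Stokes data.} A smooth function on a subanalytic open set $W\subset\PP^1\times\PP^1$ is \emph{tempered} if each of its derivatives grows at most like a power of the inverse distance to $\partial W$. We use three known facts. The algebraic de Rham cohomology of $\mathcal N$ is computed by the tempered smooth $\mathcal N$-valued forms on $U\times\hat U$. The \v Cech resolution of tempered functions for a finite subanalytic open cover is exact. For these two statements see \cite{KS1,KS2}. Finally, the tempered de Rham cohomology of $\mathcal N$ on any subanalytic open subset is finite dimensional \cite{Mor}.

Cover $U$ by finitely many contractible subanalytic open sets $W_a$: relatively compact discs, and sectors at the poles which overlap in thin sectors, with each singular direction in one such overlap. On $W_a$ the connection $L$ has a fundamental matrix $H_ae^{Q_a}$, where $H_a^{\pm1}$ is tempered and $Q_a$ is a diagonal matrix of branches of the exponential factors. On the discs $Q_a=0$. The transition matrices are words in the matrices of (\ref{eq:stokes}), so their entries are regular functions on $\R$. An entry vanishes identically unless the corresponding $e^{q_i-q_j}$ is tempered on the relevant component of the overlap. Choose a similar cover $\hat W_b$ of $\hat U$.

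On each $W_a\times\hat W_b$, and on each intersection of such sets, these fundamental matrices identify the tempered de Rham complex of $\mathcal N$ with a complex that does not depend on $(L,L')$. It is the direct sum over $i,j$ of the complexes of forms $\eta$ for which $e^{q_i(z)-\hat q_j(w)+zw}\eta$ is tempered, with the ordinary differential. The point $(L,L')$ enters only through the transition matrices in the \v Cech differential. The \v Cech--de Rham complexes are therefore the fibres of one bounded complex $K$ of free $\OO_{\R\times\hat\R}$-modules.

Filter $K$ by \v Cech degree. Each graded piece is the tensor product of $\OO_{\R\times\hat\R}$ with a complex of vector spaces with finite dimensional cohomology. Hence $K$ is perfect. By semicontinuity and (\ref{eq:jump}), $\tilde\Gamma$ is Zariski closed, and so is $\Gamma$. Near a point $\gamma=(L,\hat L)$ of $\tilde\Gamma$ a minimal model of $K$ begins with
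$$
0\longrightarrow\OO\xrightarrow{\ (f_1,\dots,f_N)\ }\OO^N\longrightarrow\cdots
$$
in degrees $1$ and $2$, and $\tilde\Gamma$ is the zero set of the $f_i$.

\emph{Step 3: the graph has no small components.} Let $A=\OO_{\R,L}/\mathfrak m^k$. The Riemann--Hilbert correspondence is a $\C$-linear equivalence. So the tautological $A$-point of $\R$ gives a connection $L_A$ with an action of $A$, flat over $A$, whose formal types are $\Psi_x\otimes A$. Then $j_{!*}L_A$ is a flat deformation of $j_{!*}L$, and its Fourier transform is a flat deformation of the middle extension of $\hat L$. Call its restriction $\hat L_A$.

By (F3), the formal type at infinity and the vanishing cycles of this deformation are constant. The formal types at the finite points are then constant too. This needs checking only on the unipotent part. There the canonical map from nearby to vanishing cycles is split surjective and the variation map is split injective, so all powers of the nilpotent monodromy operator have constant rank. Thus $\hat L_A$ defines an $A$-point of $\hat\R$, and $(L_A,\hat L_A)$ is an $A$-point of $\R\times\hat\R$ centred at $\gamma$.

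The identifications of Steps 1 and 2 hold over $A$. The inclusion $\hat L_A\subset\Four(j_*L_A)|_{\hat U}$ is a class in $H^1(K\otimes A)$ which lifts a generator of $H^1(\mathcal N)$. Hence all $f_i$ vanish at this $A$-point. As $k$ is arbitrary, the map
$$
\OO_{\R,L}\longrightarrow\OO_{\R\times\hat\R,\gamma}/(f_1,\dots,f_N)
$$
is injective. So every point of $\Gamma$ lies on an irreducible component of $\Gamma$ which dominates a component of $\M(\D)$.

\emph{Step 4: conclusion.} Such a component maps injectively and dominantly to a smooth variety, so the map is an open embedding by Zariski's main theorem. Two such components over the same component of $\M(\D)$ share a dense open set, and hence coincide. Since $\Gamma\to\M(\D)$ is bijective, it is an isomorphism. The same argument applies to the inverse transform.
\end{proof}

\section{Combinatorial description of the reduced data}\label{se:reduced}

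\subsection{Lowering the rank}

To a formal connection $\Psi$ of rank $n$ we attach two non-negative integers,
\begin{equation}\label{eq:eps}
\epsilon(\Psi)=\min_V\bigl(n+\sigma(q_V)-m_{(V,1)}\bigr),\qquad
\phi(\Psi)=\min_Q\int_1^\infty\bigl(n-N_Q(t)\bigr)\,dt .
\end{equation}
Here $V$ runs over all formal connections of rank one, $q_V$ is the factor of $V$, and $Q$ runs over all unramified factors. We have $\epsilon(\Psi)=0$ exactly when $\Psi$ is scalar. Since $m_{(V,j)}\leq m_{(V,1)}$,
\begin{equation}\label{eq:unram}
c_\alpha\geq\epsilon(\Psi)-n\qquad\hbox{for every unramified part }\alpha .
\end{equation}

\begin{df}
Formal data of rank $n$ on $\PP^1$ are \emph{reduced} if
\begin{align}
\phi_x+\sum_{y\neq x}\epsilon_y&\geq n\qquad\hbox{for every }x\in S,\label{eq:F}\\
\sum_{x\in S}\epsilon_x&\geq2n.\label{eq:C}
\end{align}
\end{df}

The next statement is the reduction step of \cite{Katz,Ar}.

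\begin{prop}\label{pr:lower}
Formal data on $\PP^1$ with $\M(\D)\neq\emptyset$ and $d>0$ can be turned into reduced data by finitely many M\"obius transformations, twists and Fourier transforms.
\end{prop}

\begin{proof}
It is enough to lower the rank whenever (\ref{eq:F}) or (\ref{eq:C}) fails. The formal types of a rank one connection can be prescribed freely, except for the formal monodromy at one point.

Suppose that (\ref{eq:F}) fails at $x$, and move $x$ to infinity. Twist so that the minimum defining $\epsilon_y$ is attained at the trivial connection for all $y\neq x$, and the minimum defining $\phi_x$ is attained at $Q=0$. By (F2) the Fourier transform has rank $\phi_x+\sum_{y\neq x}\epsilon_y<n$.

Suppose that (\ref{eq:C}) fails, and put $e=\sum\epsilon_x<2n$. Place infinity at a non-singular point and twist as before at all points of $S$. Infinity becomes a regular singular point with scalar monodromy $c$. If $c=1$, the middle extension to $\PP^1$ has Euler characteristic $2n-e>0$. This is impossible, because its $H^0$ and $H^2$ vanish by irreducibility. So $c\neq1$. By (F2) and (F3), $\hat L$ has rank $e$, has no singularity on $\C^*$, and has factors of degree at most one at infinity. At the origin it is regular, and its monodromy is semisimple with eigenvalues $c^{\pm1}$ and $1$, of multiplicities $n$ and $e-n$. Twist by a power of $w$ which makes the first eigenvalue equal to $1$. A second Fourier transform then has rank $e-n<n$.
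\end{proof}

\subsection{Estimates at one singular point}

Fix $n\geq2$. We call a real number \emph{large} if it is positive and at least $n/3-2$. We shall write $d-2$ as a sum of non-negative terms and show that one of them is large unless the data are in Table \ref{tab:list}. We use two elementary inequalities between integers:
\begin{equation}\label{eq:elem}
a(b-a)\geq b-1\quad(0<a<b),\qquad
(n-n_0)(2n_0-n)\geq\frac{n-1}{2}\quad\Bigl(\frac n2<n_0<n\Bigr).
\end{equation}

\begin{lemma}\label{le:local}
Let $0\leq u\leq\min(n,\phi(\Psi))$.
\begin{itemize}
\item[(a)] For every ramified part $\alpha$,
$$
c_\alpha-r_\alpha u\ \geq\ n-\lfloor n/r_\alpha\rfloor-m_\alpha\ \geq\ 0 .
$$
\item[(b)] If $\Psi$ is neither tame nor binary, there is a set $J$ of parts such that $\sum_{\alpha\in J}m_\alpha(c_\alpha-r_\alpha u)$ is large.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Write $q=q_\alpha$ and $r=r_\alpha$. Let $t_1$ be the largest non-integer exponent of $z^{-1}$ in $q$, and let $r_1$ be its denominator, so that $2\leq r_1\leq r$. Let $Q$ be the sum of the terms of $q$ with exponent greater than $t_1$. Then $Q$ is unramified and $N_q(t)=N_Q(t)$ for $t\geq t_1$.

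Two discs of the form $\{q':\deg(q'-q'')\leq t\}$ with the same $t$ are equal or disjoint, and Galois conjugate discs contain equally many $q_i$. The disc centred at $q$ has at least $r_1$ conjugates if $t<t_1$, and exactly $r$ conjugates if $t<1/r$. Therefore
\begin{equation}\label{eq:discs}
N_q(t)\leq n/r_1\quad(t<t_1),\qquad N_q(t)\leq\lfloor n/r\rfloor\quad(t<1/r).
\end{equation}
We claim that
\begin{equation}\label{eq:claim}
\int_{1/r}^\infty\bigl(n-N_q(t)\bigr)\,dt\geq u .
\end{equation}
If $t_1<1$, then $N_q=N_Q$ on $[1,\infty)$ and the integral is at least $\phi(\Psi)$. If $t_1>1$, then (\ref{eq:discs}) gives
$$
\int_{1/r}^{t_1}\bigl(n-N_q(t)\bigr)\,dt\ \geq\ n\Bigl(t_1-\frac1{r_1}\Bigr)\Bigl(1-\frac1{r_1}\Bigr)\ \geq\ n\min(1,t_1-1).
$$
To check the last inequality for $r_1=2$, note that $t_1=3/2$ or $t_1\geq5/2$. For $r_1\geq3$ it follows from $\frac23(t_1-\frac13)\geq\min(1,t_1-1)$. Now if $t_1>2$, the integral in (\ref{eq:claim}) is at least $n\geq u$. If $1<t_1<2$, it is at least
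$$
n(t_1-1)+\int_{t_1}^\infty(n-N_Q)\,dt\ \geq\ \int_1^\infty(n-N_Q)\,dt\ \geq\ \phi(\Psi)\ \geq\ u .
$$
This proves the claim. Adding the integral over $[0,1/r]$ and using (\ref{eq:discs}), we get $r\sigma(q)\geq ru+n-\lfloor n/r\rfloor$. This is the first inequality in (a). The second follows from $m_\alpha\leq\lfloor n/r\rfloor$.

(b) Suppose that there is a ramified part $\alpha$, and take $J=\{\alpha\}$. If $r_\alpha\geq3$, then (a) gives $c_\alpha-r_\alpha u\geq n/3$. If $r_\alpha=2$, then $m_\alpha<n/2$ because $\Psi$ is not binary. By (a) and (\ref{eq:elem}) the sum is at least $m_\alpha(\lceil n/2\rceil-m_\alpha)\geq\lceil n/2\rceil-1$, which is large.

Now let all parts be unramified, and let $n_\alpha\geq m_\alpha$ be the number of $q_i$ equal to $q_\alpha$. Then $N_{q_\alpha}=n_\alpha$ on $[0,1)$, so
$$
c_\alpha-u\ \geq\ n-n_\alpha-m_\alpha+\phi(\Psi)-u\ \geq\ n-n_\alpha-m_\alpha .
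$$
Suppose that some factor occurs $n_0>n/2$ times. Then $n_0<n$ because $\Psi$ is not tame. Let $J$ consist of the parts with a different factor. Their multiplicities add up to $n-n_0$, and each has $n-n_\alpha-m_\alpha\geq2n_0-n$. The sum is large by (\ref{eq:elem}). In the remaining case $n_\alpha\leq\lfloor n/2\rfloor$ for all $\alpha$. As $\Psi$ is not binary, some $\alpha$ has $m_\alpha<n/2$, and $J=\{\alpha\}$ gives at least $m_\alpha(\lceil n/2\rceil-m_\alpha)$, which is large.
\end{proof}

We call $\Psi$ \emph{light} if $\epsilon(\Psi)<n$ and \emph{heavy} otherwise. Tame types are light. A binary type which is not tame is heavy, because $m_{(V,1)}\leq\sigma(q_V)$ for every $V$ of rank one.

\begin{cor}\label{co:local}
\begin{itemize}
\item[(a)] Let $\Psi$ be heavy and $0\leq u\leq\min(n,\phi(\Psi),\epsilon(\Psi)-n)$. Then $\delta(\Psi)-n^2-nu\geq0$, and this number is large unless $\Psi$ is binary.
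\item[(b)] Let $\Psi$ be light. Then $\delta(\Psi)-n\epsilon(\Psi)\geq0$, and this number is large unless $\Psi$ is tame.
\item[(c)] If $\Psi$ is not scalar, then $\delta(\Psi)\geq n$.
\end{itemize}
\end{cor}

\begin{proof}
By (\ref{eq:delta}),
$$
\delta-n^2-nu=\sum_\alpha m_\alpha(c_\alpha-r_\alpha u),\qquad
\delta-n\epsilon=\sum_\alpha m_\alpha\bigl(c_\alpha+r_\alpha(n-\epsilon)\bigr).
$$
In case (a) all terms of the first sum are non-negative, by (\ref{eq:unram}) and Lemma \ref{le:local}(a). Lemma \ref{le:local}(b) finishes the proof. In case (b) the same argument applies to the second sum, with $u=0$. Statement (c) follows from (a) with $u=0$ and from (b).
\end{proof}

It remains to describe the tame types. Let $\mu$ be the largest multiplicity of a part. Then $\epsilon=n-\mu$ and
$$
B:=\delta-n\epsilon=\sum_\alpha m_\alpha(\mu-m_\alpha).
$$
So $B=0$ exactly when all multiplicities are equal. If $B>0$, then
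\begin{equation}\label{eq:tame}
B\geq\mu-1,\qquad\quad B\geq2\mu-2\ \hbox{ if }\mu\hbox{ divides }n .
\end{equation}
Indeed, in the second case there are at least two smaller parts. By concavity we also have $B\geq\rho(\mu-\rho)$, where $\rho$ is the remainder of $n$ modulo $\mu$. By (\ref{eq:elem}), $B$ is therefore large if $n/2<\mu<n$. Combining this with Corollary \ref{co:local}(b), we obtain:

\smallskip
\noindent$(*)$\quad\emph{If $\Psi$ is light, not scalar, and $\delta-n\epsilon$ is not large, then $\Psi$ is tame and $n/2\leq\epsilon<n$. If moreover $\epsilon=n/2$, then $\Psi$ is binary.}

\subsection{The global estimate}

\begin{prop}\label{pr:global}
Let $\D$ be reduced data on $\PP^1$ of rank $n\geq2$, with $d\geq2$. Then either $d>2$ and $n\leq3d$, or $d=2$ and the non-scalar points of $\D$ form one of the types in Table \ref{tab:list}.
\end{prop}

\begin{proof}
Scalar points have $\delta=\epsilon=0$, and we ignore them. Put
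$$
G=d-2=\sum_x\delta_x-2n^2\geq0 .
$$
If $G$ is large, the first alternative holds. Assume that $G$ is not large. If all points are binary, (\ref{eq:binary}) shows that $G$ is a multiple of $n^2/2$, so it vanishes and
\begin{equation}\label{eq:four}
\sum_x\bigl(1+\lceil\kappa_x\rceil\bigr)=4 .
\end{equation}
The solutions of (\ref{eq:four}) are exactly the ten Painlev\'e rows of Table \ref{tab:list}. So we must show that either all points are binary, or $\D$ is of type $E_6$, $E_7$ or $E_8$. In each case below $G$ is written as a sum of non-negative terms, none of which can be large.

\emph{At least two heavy points.} If $x$ and $x'$ are heavy, then
$$
G=(\delta_x-n^2)+(\delta_{x'}-n^2)+\sum_{y\neq x,x'}\delta_y .
$$
By Corollary \ref{co:local}(a) and (c), both $x$ and $x'$ are binary and there is no other point.

\emph{Exactly one heavy point.} Call it $x$, and put $e=\sum_{y\neq x}\epsilon_y$ and $u=\max(0,n-e)$. By (\ref{eq:F}) we have $u\leq\phi_x$. By (\ref{eq:C}) and heaviness we have $u\leq\epsilon_x-n$. So Corollary \ref{co:local}(a) applies to the first term of
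$$
G=(\delta_x-n^2-nu)+n(e+u-n)+\sum_{y\neq x}(\delta_y-n\epsilon_y),
$$
and $x$ is binary. The first two terms are then multiples of $n$, so they vanish. By (\ref{eq:binary}), $u$ is a multiple of $n/2$, and hence $e=n-u\in\{0,n/2,n\}$. By $(*)$ each $y\neq x$ has $n/2\leq\epsilon_y<n$. This forces $\epsilon_y=n/2$, so $y$ is binary.

\emph{No heavy point.} Here
$$
G=n\Bigl(\sum_y\epsilon_y-2n\Bigr)+\sum_y(\delta_y-n\epsilon_y).
$$
The first term is non-negative by (\ref{eq:C}), so it vanishes. By $(*)$ all points are tame and there are three or four of them. If there are four, all have $\epsilon_y=n/2$ and are binary. If there are three, their largest multiplicities satisfy
$$
\mu_1+\mu_2+\mu_3=n,\qquad n/2\geq\mu_1\geq\mu_2\geq\mu_3 .
$$
By (\ref{eq:tame}), a point with $\mu_i\geq n/3$ has $B_i=0$, so that $\mu_i$ divides $n$. Hence $\mu_1=n/3$ or $\mu_1=n/2$. In the first case all $\mu_i$ equal $n/3$ and the type is $E_6$.

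In the second case $n$ is even and $n/4\leq\mu_2<n/2$. Suppose that $n/4<\mu_2<n/3$. Put $\rho=n-3\mu_2\geq1$ and $\rho'=4\mu_2-n\geq2$, so that $n=4\rho+3\rho'$. Then $B_2\geq\rho\rho'>0$ and
$$
\rho\rho'-\Bigl(\frac n3-2\Bigr)=(\rho-1)\Bigl(\rho'-\frac43\Bigr)+\frac23>0 .
$$
So $B_2$ is large, which is excluded. Therefore $(\mu_2,\mu_3)$ equals $(n/4,n/4)$ or $(n/3,n/6)$. The second inequality in (\ref{eq:tame}) gives $B_2=B_3=0$, and the type is $E_7$ or $E_8$.
\end{proof}

\begin{remark}
The bound for reduced data cannot be improved. The Fuchsian data with multiplicities $(3m,3m)$, $(2m,2m,2m)$, $(m,m,m,m,m,m-1,1)$ are reduced, and have $n=6m$ and $d=2m$ (see \cite{Os}).
\end{remark}

\begin{proof}[Proof of Theorem \ref{th:reduction}]
Apply Propositions \ref{pr:lower} and \ref{pr:global}, and remove the scalar points by a twist. The last statement is Theorem \ref{th:fourier}.
\end{proof}

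\begin{proof}[Proof of Theorem \ref{th:finite}]
In genus zero the rank bound is contained in Theorem \ref{th:reduction}. For $g\geq2$, (\ref{eq:dim}) gives $(2g-2)n^2\leq d-2$. For $g=1$ there is a non-scalar point because $d>2$, so $n\leq d-2$ by Corollary \ref{co:local}(c).

We may thus assume that $n$ and $g$ are bounded in terms of $d$. Then (\ref{eq:dim}) bounds $\sum\delta_x$. This bounds the number of non-scalar points by Corollary \ref{co:local}(c). It also bounds the number of singular directions, since $\Irr(\Psi_x^\vee\otimes\Psi_x)\leq\delta_x$. The scalar points together contribute one scalar factor to (\ref{eq:stokes}). Hence only finitely many shapes occur.
\end{proof}

\section{Two-dimensional wild character varieties and Painlev\'e monodromy manifolds}\label{se:surfaces}

We now identify the varieties with $d=2$. A subset is \emph{cofinite} if its complement is finite. We shall use the following observation twice.

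\begin{lemma}\label{le:hartogs}
Let $X$ be an irreducible quasi-affine surface and $Y$ a normal affine surface. Suppose that an open subset of $X$ is identified with a cofinite subset of $Y$, and that this identification extends to a morphism $X\to Y$. Then the morphism is an open embedding with cofinite image. The extension exists if $X$ is normal and the open subset is cofinite in $X$.
\end{lemma}

\begin{proof}
Regular functions on a normal surface extend across finite sets. This gives the last statement. It also shows that $\OO(Y)\to\OO(X)$ is an isomorphism, and a quasi-affine variety is open in the spectrum of its ring of functions.
\end{proof}

\subsection{Positive genus}\label{su:genus}

By (\ref{eq:dim}) and Corollary \ref{co:local}(c) we have $g=1$, and all singular points are scalar. The monodromy relation reads $XYX^{-1}Y^{-1}=\zeta$ with $\zeta^n=1$. Irreducible solutions of size $n$ exist only if $\zeta$ has order $n$. They are then clock and shift matrices, classified by the scalars $X^n$ and $Y^n$. So $\M\cong(\C^*)^2$.

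\subsection{The Fuchsian types}\label{su:fuchs}

For $PVI$, $E_6$, $E_7$, $E_8$, let $(d_1,\dots,d_k)$ be
$$
(2,2,2,2),\qquad(3,3,3),\qquad(2,4,4),\qquad(2,3,6)
$$
respectively, and put $\ell=\max d_i$, so that $n=\ell m$. Let $u_{i1},\dots,u_{id_i}$ be the eigenvalues of the parts at the $i$-th pole. The points of $\M$ are simple modules over the generalized double affine Hecke algebra
$$
H=\C\langle A_1,\dots,A_k\rangle\Big/\Bigl(\prod_{j}(A_i-u_{ij})=0,\quad A_1\cdots A_k=1\Bigr).
$$
Put $\zeta=\prod_{i,j}u_{ij}^{\ell/d_i}$. Taking determinants gives $\zeta^m=1$. We use the following result of \cite{EOR}: \emph{if $\zeta$ has finite order $N$, then $H$ is a prime algebra of PI degree $\ell N$, finite over its centre $Z$, and $\Spec Z$ is a possibly singular del Pezzo surface of degree $3,3,2,1$ respectively, with an anticanonical curve removed.} That curve is a triangle for $PVI$, and is nodal in the other three cases.

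\begin{prop}\label{pr:fuchs}
If $\M\neq\emptyset$, then $\zeta$ has order $m$ and $\M$ is a cofinite subset of $\Spec Z$. In particular $\M$ is irreducible.
\end{prop}

\begin{proof}
Simple $H$-modules have dimension at most $\ell N$, and $N$ divides $m$. Hence $N=m$. By the Artin--Procesi theorem, the simple modules of dimension $\ell m$ are parametrised by an open subset of $\Spec Z$, and $\M$ is locally closed in it.

Every point of $\Spec Z$ lies under a simple module, say of dimension $n'\leq\ell m$. This module has at most $d_i$ parts at the $i$-th pole, so
$$
\sum_i\delta_i\leq n'^2\sum_i(1-1/d_i)=2n'^2 .
$$
Equality holds only if there are exactly $d_i$ parts, all of the same multiplicity, for each $i$. In that case $n'=\ell m'$ and $\zeta^{m'}=1$, so $m'=m$ and the module belongs to $\M$. All other simple modules have $d=0$ by (\ref{eq:dim}). Their formal data belong to a finite list, so they are finite in number.
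\end{proof}

This settles the types $E_6$, $E_7$ and $E_8$.

\subsection{The Painlev\'e types of rank two}\label{su:ranktwo}

Let $m=1$. After a twist the structure group is $SL_2(\C)$. The affine quotient $\overline\M$ of the variety of all solutions of (\ref{eq:stokes}), with conjugacy classes replaced by their closures, is by definition the Painlev\'e monodromy manifold. It is an irreducible cubic surface \cite{vdPS}, \cite[Table 1]{CMR}.\footnote{For $PIII^{D_8}$ the connection matrix is defined only up to sign. The quotient is the cubic $x_1x_2x_3+x_1^2+x_2^2-x_2=0$ of \cite{CMR}.} A point of $\overline\M\setminus\M$ is either a sum of two rank one connections, or an irreducible connection with a scalar monodromy in place of a Jordan block, and hence with $d=0$. There are finitely many of each. So $\M$ is cofinite in $\overline\M$, and $\overline\M$ is normal, being a hypersurface with isolated singularities.

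\subsection{A Frobenius map for $PVI$}\label{su:frob}

Proposition \ref{pr:fuchs} already shows that the variety of type $PVI$ lies in a cubic surface for every $m$. For the irregular types we need an explicit identification which keeps track of the eigenspaces. The use of $m$-th powers at a root of unity is familiar from \cite{EOR} and from the Chebyshev map of Bonahon and Wong \cite{BW}.

Let $\M_m$ be the variety of type $PVI$ and rank $2m$. Its points are irreducible quadruples with
$$
A_1A_2A_3A_4=1,\qquad(A_i-a_i)(A_i-b_i)=0,
$$
for which $P_i=\ker(A_i-a_i)$ and $\bar P_i=\ker(A_i-b_i)$ have dimension $m$. We allow $a_i=b_i$. The number $\zeta=\prod a_ib_i$ is a primitive $m$-th root of unity. Let $\F$ be the $PVI$ monodromy manifold of rank two with eigenvalues $a_i^m,b_i^m$. Objects attached to $\F$ carry a prime. Define regular functions on $\M_m$ by
$$
f_{ij}=\det\Bigl((A_i-b_i)(A_j-a_j)\big|_{P_i}\Bigr).
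$$
In rank two the same formula gives $f'_{ij}=\Tr(A_i'A_j')-a_i^ma_j^m-b_i^mb_j^m$. Thus $(f'_{12},f'_{23},f'_{13})$ embeds $\F$ in $\C^3$ as the Fricke cubic, whose equation is quadratic in $f'_{13}$ with constant leading coefficient.

\begin{prop}\label{pr:frob}
The map $\Phi=(-1)^{m-1}(f_{12},f_{23},f_{13})$ is an open embedding $\M_m\to\F$ with cofinite image. On a cofinite subset of $\M_m$ and for $i\neq j$, an eigenspace of $A_i$ is transversal to an eigenspace of $A_j$ if and only if the corresponding eigenlines of $A_i'$ and $A_j'$ are distinct.
\end{prop}

\begin{proof}
\emph{Step 1: a chart.} Put $X=A_1A_2$ and $\varpi=a_1b_1a_2b_2$. The quadratic relations show that $X+\varpi X^{-1}$ commutes with $A_1$ and $A_2$, and that
\begin{equation}\label{eq:hecke}
\varpi X^{-1}A_1-A_1X=a_1b_1(a_2+b_2)-(a_1+b_1)X .
\end{equation}
The same holds for $A_3,A_4$, with $X^{-1}$ and $\zeta/\varpi$ in place of $X$ and $\varpi$. Since $\zeta^m=1$, the element $X^m+\varpi^mX^{-m}$ is a polynomial both in $X+\varpi X^{-1}$ and in $X^{-1}+(\zeta/\varpi)X$. It is therefore a scalar $x$. By the \emph{chart} we mean the open set where $x$ avoids a sufficiently large finite set. We define the chart of $\F$ by the same condition on $\Tr(A_1'A_2')$.

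On the chart write $x=\mu^m+\varpi^m\mu^{-m}$. Then $X$ is diagonalisable, with eigenvalues among the $2m$ distinct numbers
$$
\mu_k=\mu\zeta^{-k},\qquad\nu_k=\varpi/\mu_k,\qquad k\in\mathbb Z/m .
$$
By (\ref{eq:hecke}), $A_1$ preserves the sum of the eigenspaces for $\mu_k$ and $\nu_k$, and its diagonal blocks there are scalars depending only on $\mu_k$. By the quadratic relation, the product of its off-diagonal blocks is a scalar depending only on $\mu_k$, which is non-zero on the chart. The same holds for $A_3$ and the pair $\nu_k,\mu_{k+1}$. So all $2m$ eigenspaces have the same dimension, which must be one. Let $e_k$ and $e_k^*$ be eigenvectors for $\mu_k$ and $\nu_k$.

Let $r_{i,k}$ be the upper right entry of $A_i$ on the plane $\langle e_k,e_k^*\rangle$ for $i=1,2$, and on the plane $\langle e_k^*,e_{k+1}\rangle$ for $i=3,4$. Let $s_k(P)$ be the slope of the line cut out by an eigenspace $P$ on the same plane. From (\ref{eq:hecke}) we compute
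\begin{equation}\label{eq:slopes}
\begin{aligned}
s_k(P_1)&=\frac{b_1(a_1a_2-\mu_k)(a_1b_2-\mu_k)}{r_{1,k}\,(\varpi-\mu_k^2)},\qquad\quad
r_{2,k}=\frac{a_2b_2\,r_{1,k}}{-\mu_k},\\[1mm]
s_k(P_2)&=\frac{-\mu_k(a_1a_2-\mu_k)(b_1a_2-\mu_k)}{a_2\,r_{1,k}\,(\varpi-\mu_k^2)} .
\end{aligned}
\end{equation}
The slopes of $\bar P_1$ and $\bar P_2$ are obtained by exchanging $a_i$ and $b_i$. For $A_3,A_4$ one replaces $\varpi$ by $\zeta/\varpi$ and $\mu_k$ by $\mu_k/\varpi$. The denominator $\varpi-\mu_k^2$ then becomes $\varpi^{-2}(\zeta\varpi-\mu_k^2)$. Conversely, any non-zero $r_{1,k},r_{3,k}$ define a point of the chart. For fixed $\mu$, their only invariant under rescaling of the basis is the product $\prod_kr_{1,k}r_{3,k}\in\C^*$.

\emph{Step 2: passing to rank two.} Define a rank two quadruple by the same formulae, with $a_i,b_i,\mu$ replaced by their $m$-th powers. Choose $r_1'$ and $r_3'$ so that
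\begin{equation}\label{eq:mult}
s(P')=\prod_ks_k(P)
\end{equation}
holds for $P=P_1$ and $P=P_3$. The ratios of slopes in (\ref{eq:slopes}) are products of monomials in the $a_i,b_i$ and of factors $(c-\mu_k)^{\pm1}$, where $c$ is such a monomial or zero. We have
$$
\prod_k(c-\mu_k)=c^m-\mu^m,\qquad\prod_k(\varpi-\mu_k^2)(\zeta\varpi-\mu_k^2)=(\varpi^m-\mu^{2m})^2 .
$$
The first identity shows that (\ref{eq:mult}) holds for all the eigenspaces. The two together give
\begin{equation}\label{eq:rr}
r_i'r_j'=\prod_kr_{i,k}r_{j,k},\qquad i\in\{1,2\},\ j\in\{3,4\}.
\end{equation}
In particular, for each value of $x$ we obtain a bijection between the corresponding fibres of the two charts.

\emph{Step 3: this map is $\Phi$.} Working plane by plane,
$$
f_{12}=\prod_k\mu_k^{-1}(a_1a_2-\mu_k)(b_1b_2-\mu_k)=(-1)^{m-1}f_{12}' .
$$
Next let $V_+$ and $V_-$ be spanned by the $e_k$ and the $e_k^*$ respectively, and take $i\in\{1,2\}$ and $j\in\{3,4\}$. The spaces $P_i,\bar P_i$ are graphs of maps $T_i,\bar T_i:V_+\to V_-$, and $P_j,\bar P_j$ are graphs of maps $T_j,\bar T_j:V_-\to V_+$. Let $R_i:V_-\to V_+$ and $R_j:V_+\to V_-$ be the off-diagonal blocks of $A_i$ and $A_j$. Under $P_i\cong V_+$, the operator defining $f_{ij}$ is
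$$
R_i\,(1-\bar T_i\bar T_j)\,R_j\,(1-T_jT_i).
$$
The maps $R_iR_j$, $\bar T_i\bar T_j$ and $T_jT_i$ are weighted cyclic shifts. By (\ref{eq:mult}) and (\ref{eq:rr}),
\begin{equation}\label{eq:dets}
\det(R_iR_j)=(-1)^{m-1}r_i'r_j',\qquad\det(1-T_jT_i)=1-s(P_i')\,s(P_j'),
\end{equation}
and likewise for $\bar T_i\bar T_j$. Hence $f_{ij}=(-1)^{m-1}f_{ij}'$. Exchanging the roles of the two families of planes gives the same for $f_{ji}$.

So $\Phi$ maps the chart of $\M_m$ bijectively onto the chart of $\F$. Both are smooth, so this is an isomorphism. The second formula in (\ref{eq:dets}) shows that $P_i\cap P_j\neq0$ exactly when $P_i'=P_j'$, and similarly for the other eigenspaces. For the pairs $\{1,2\}$ and $\{3,4\}$, all eigenspaces are transversal on both charts, because a common eigenvector would force a special value of $\mu$.

\emph{Step 4: conclusion.} The chart is dense in $\M_m$ by Proposition \ref{pr:fuchs}. So $\Phi(\M_m)\subset\F$, and $x=\Phi^*\Tr(A_1'A_2')$ everywhere. Repeat Steps 1--3 for the relation $A_2A_3A_4A_1=1$, with $X=A_2A_3$. By Step 3 this yields the same map $\Phi$, on a second chart. The two charts cover a cofinite subset of $\F$, since $(f'_{12},f'_{23}):\F\to\C^2$ is finite. Lemma \ref{le:hartogs} now completes the proof.
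\end{proof}

\subsection{The nine confluent types}\label{su:confluent}

We now undo the confluence, and realise each of the remaining varieties as an open subset of a variety of type $PVI$. Factorisations of Stokes data into regular monodromies are well known; see \cite{B2,Kl,HY}. We give the short argument that we need.

Consider a binary point with integer Katz invariant $k\geq1$. The fibre is graded as $V_+\oplus V_-$, with summands of dimension $m$. Let $U_+$ and $U_-$ be the block unitriangular groups which fix $V_+$ and $V_-$ pointwise. The local factor in (\ref{eq:stokes}) is
\begin{equation}\label{eq:factor}
u_1\ell_1\cdots u_k\ell_k\,h,\qquad u_j\in U_+,\quad\ell_j\in U_-,\quad h={\rm diag}(h_+,h_-),
\end{equation}
where $h_\pm$ are scalars. Choose block scalar matrices $\tau_j={\rm diag}(\alpha_j,\beta_j)$ with $\alpha_j\neq\beta_j$ and $\tau_0\cdots\tau_k=h$. A triangular change of variables rewrites (\ref{eq:factor}) as
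$$
B_0B_1\cdots B_k,\qquad B_0\in\tau_0U_+,\quad B_j\in v_j\,\tau_jU_-\,v_j^{-1},\quad v_j\in U_+,\quad v_k=1 .
$$
Each $B_j$ is semisimple, with eigenvalues $\alpha_j,\beta_j$ of multiplicity $m$. We have $\ker(B_0-\alpha_0)=V_+$ and $\ker(B_j-\beta_j)=v_jV_-$. Therefore
\begin{equation}\label{eq:trans}
\ker(B_j-\beta_j)\hbox{ is transversal to }\ker(B_0-\alpha_0),\qquad j=1,\dots,k .
\end{equation}
Conversely, matrices $B_j$ with these eigenvalues which satisfy (\ref{eq:trans}) determine the grading, the $v_j$, and hence the Stokes matrices.

The Katz invariant $k-\frac12$ corresponds to the open subset where the off-diagonal block $b$ of $\ell_k$ is invertible. Indeed, on this subset
$$
\ell_k=u\,\dot w\,u',\qquad\dot w=\begin{pmatrix}0&-b^{-1}\\ b&0\end{pmatrix},
$$
with $u,u'\in U_+$ determined by $b$. After a change of frame by $h^{-1}u'h$, the product (\ref{eq:factor}) becomes a product of $2k-1$ arbitrary alternating Stokes matrices and of $\dot wh$. The latter is an arbitrary block antidiagonal matrix with square $-h_+h_-$. These are the Stokes data of Katz invariant $k-\frac12$, and they depend on $h$ only through $h_+h_-$. In terms of the $B_j$, the block $b$ is invertible exactly when
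\begin{equation}\label{eq:trans2}
\ker(B_k-\alpha_k)\hbox{ is transversal to }\ker(B_0-\alpha_0).
\end{equation}

Apply this at every irregular point. By (\ref{eq:four}) we obtain four matrices with product one, that is, data of type $PVI$. We choose the $\tau_j$ generically, subject to the given values of $h_\pm$ in the unramified case and of $h_+h_-$ in the ramified case.

\begin{lemma}\label{le:open}
For this choice, $\M$ is the open subset of $\M_m$ defined by the conditions (\ref{eq:trans}) at the irregular points and (\ref{eq:trans2}) at the ramified points.
\end{lemma}

\begin{proof}
Only the notions of irreducibility remain to be compared. A subobject of the Stokes data is invariant under all the $B_j$. Conversely, let $V'$ be a subspace of dimension $n'$ which is invariant under the four matrices. At an irregular point put
$$
n_0=\dim\bigl(V'\cap\ker(B_0-\alpha_0)\bigr),\qquad n_j=\dim\bigl(V'\cap\ker(B_j-\beta_j)\bigr).
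$$
The determinants of the four matrices on $V'$ have product one, and this point contributes the monomial
$$
\alpha_0^{n_0}\beta_0^{n'-n_0}\prod_{j\geq1}\alpha_j^{n'-n_j}\beta_j^{n_j}.
$$
By genericity this monomial must be constant on the torus of allowed $\tau_j$. So $n_0+n_j=n'$ for all $j\geq1$, and in the ramified case also $n_0=n'/2$. By (\ref{eq:trans}), $V'$ is the direct sum of its intersections with $V_+$ and $v_jV_-$, for each $j\geq1$. Hence $V'$ is graded and is preserved by the $v_j$ and by the Stokes matrices. In the ramified case $b$ maps $V'\cap V_+$ onto $V'\cap V_-$, so $V'$ is also preserved by $u$, $u'$ and $\dot w$. Thus $V'$ is a subobject of the Stokes data.
\end{proof}

\begin{prop}\label{pr:painleve}
For every $m\geq1$, a wild character variety of one of the ten Painlev\'e types and of rank $2m$ is isomorphic to a cofinite subset of a Painlev\'e monodromy manifold of the same type.
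\end{prop}

\begin{proof}
For $PVI$ this is Proposition \ref{pr:frob}. In the other cases consider the rank two data with the same Katz invariants, in which $h_\pm$ and the eigenvalues at the regular points are replaced by their $m$-th powers. Let $\M'$ be their character variety and $\overline{\M'}$ their monodromy manifold. We may choose the $\tau_j$ so that the $\tau_j^m$ are generic for these data as well.

By Lemma \ref{le:open}, $\M\subset\M_m$ and $\M'\subset\F$ are defined by the same transversality conditions, up to the finitely many points of $\F$ excluded in Section \ref{su:ranktwo}. By Proposition \ref{pr:frob}, $\Phi$ identifies a cofinite subset of $\M$ with a cofinite subset of $\M'$, and hence of $\overline{\M'}$. Now apply Lemma \ref{le:hartogs}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:surfaces}]
Positive genus was treated in Section \ref{su:genus}. In genus zero, Theorem \ref{th:reduction} gives an algebraic isomorphism with a variety from Table \ref{tab:list}. This variety is described by Proposition \ref{pr:fuchs} or Proposition \ref{pr:painleve}. All the surfaces obtained are normal, since they are local complete intersections which are smooth outside a finite set. Removing a non-empty finite set from a normal affine surface never gives an affine variety, and this proves the last statement.
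\end{proof}

\begin{remark}
The types $PV_{deg}$ and $PIII^{D_6}$ are known to give the same cubic surfaces, and so are $PII^{FN}$ and $PII^{JM}$ (see \cite{CMR}). The list in Theorem \ref{th:surfaces} thus consists of eight families of Painlev\'e cubics, three families of affine del Pezzo surfaces, and the torus.
\end{remark}

\end{document}
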